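\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}

\title{Fractional clique decompositions close to the minimum degree threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fractional $K_r$-decomposition of a graph gives non-negative weights to its cliques of order $r$ so that every edge receives total weight one. We show that for all $\epsilon>0$ and all large $r$, minimum degree $\left(1-\frac{0.7-\epsilon}{r}\right)n$ forces an $n$-vertex graph to have such a decomposition. Montgomery proved this with $0.01$ in place of $0.7$, and a construction of Delcourt, Henderson, Lesgourgues and Postle shows that no constant above $2\sqrt2-2\approx0.828$ is possible. By a theorem of Glock, K\"uhn, Lo, Montgomery and Osthus, the same degree condition gives an $F$-decomposition of every large $F$-divisible graph, for every graph $F$ of chromatic number $r$.
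\end{abstract}

\section{Introduction}

Wilson~\cite{wilson} proved that the edges of a large complete graph can be partitioned into copies of a given graph whenever the obvious divisibility conditions hold. Extremal design theory asks how many edges may be missing at each vertex before this fails. For triangles the answer is now known. In this paper we treat large cliques, for which the best published upper and lower bounds differ by a factor of more than $80$. We reduce this factor to less than $1.19$.

We use the following terms. An \emph{$r$-clique} is a set of $r$ pairwise adjacent vertices. Every vertex counts as a \emph{non-neighbour} of itself, so an $n$-vertex graph has minimum degree at least $(1-\alpha)n$ exactly when each vertex has at most $\alpha n$ non-neighbours. An \emph{$F$-decomposition} of $G$ is a partition of its edges into copies of $F$. The graph $G$ is \emph{$F$-divisible} if the number of edges of $F$ divides that of $G$, and the greatest common divisor of the degrees of $F$ divides every degree of $G$. A \emph{fractional $K_r$-decomposition} of $G$ is a non-negative weighting of its $r$-cliques in which the cliques through each edge have total weight one.

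Barber, K\"uhn, Lo and Osthus~\cite{bklo} reduced the asymptotic form of Nash-Williams' conjecture, that minimum degree $\frac34n$ suffices for triangles, to its fractional version. Garaschuk~\cite{garaschuk} obtained fractional triangle decompositions from minimum degree $0.956n$, and Dross~\cite{dross} lowered the constant to $0.9$. After further improvements, Delcourt and Postle~\cite{dp} proved the conjecture.

For general $r$, bounds on the fractional problem were given by Yuster~\cite{yuster}, by Dukes~\cite{dukes}, and by Barber, K\"uhn, Lo, Montgomery and Osthus~\cite{bklmo}. The first bound of the right order, and the best published one that we know for large $r$, is due to Montgomery.

\begin{theo}[Montgomery~\cite{montgomery}]\label{mont}
For $r\ge4$, every large enough $n$-vertex graph with minimum degree at least $\left(1-\frac1{100r}\right)n$ has a fractional $K_r$-decomposition.
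\end{theo}

The threshold was long expected to be $1-\frac1{r+1}$. This was recently disproved for every $r\ge4$, and for large $r$ even the leading constant is wrong.

\begin{theo}[Delcourt, Henderson, Lesgourgues and Postle~\cite{dhlp}]\label{lower}
Let $\epsilon>0$ and let $r$ be large enough. For infinitely many $n$, some $K_r$-divisible $n$-vertex graph with minimum degree at least $\left(1-\frac{2\sqrt2-2+\epsilon}{r}\right)n$ has no fractional $K_r$-decomposition.
\end{theo}

The authors of~\cite{dhlp} leave open whether their constant is optimal. We do not settle this, but we show that it is not far from the truth.

\begin{theo}\label{main}
For every $\epsilon>0$ there is an $r_0$ such that, for all $r\ge r_0$, every $n$-vertex graph with minimum degree at least $\left(1-\frac{7/10-\epsilon}{r}\right)n$ has a fractional $K_r$-decomposition.
\end{theo}

The passage to exact decompositions is provided by the following result.

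\begin{theo}[Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{gklmo}]\label{transfer}
Let $F$ have chromatic number $r\ge3$, and suppose that every large enough $n$-vertex graph with minimum degree at least $\delta n$ has a fractional $K_r$-decomposition. Then for all $\epsilon>0$, every large enough $F$-divisible $n$-vertex graph with minimum degree at least $\left(\max\left(\delta,1-\frac1{r+1}\right)+\epsilon\right)n$ has an $F$-decomposition.
\end{theo}

Since $\frac1{r+1}\ge\frac7{10r}$ for $r\ge3$, Theorems~\ref{main} and~\ref{transfer} give the following.

\begin{theo}\label{exact}
For every $\epsilon>0$ there is an $r_0$ with the following property. If $F$ has chromatic number $r\ge r_0$, then every large enough $F$-divisible $n$-vertex graph with minimum degree at least $\left(1-\frac{7/10-\epsilon}{r}\right)n$ has an $F$-decomposition.
\end{theo}

As in~\cite{garaschuk,dp}, we work with the edge weighting supplied by Farkas' lemma. We refute it with a random clique, grown greedily while vertex weights are updated. Such processes are standard in the study of independent sets and colourings. The degrees we use, measured through an auxiliary vertex weighting, resemble those of Martinsson and Steiner~\cite{ms}. Averaging over random subgraphs, which we use in the last step, is also a known device; see~\cite{montgomery}.

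Two further ideas drive the proof. Before the process starts, we forbid as many heavy edges as it can afford. While it runs, we use the room freed by each step to cancel part of the positive correlation that it creates.

\section{Proof of Theorem~\ref{main}}

Call a weighting $w:E(G)\to\mathbb R$ \emph{valid} if the edges of every $r$-clique have non-negative total weight. Write $w(G)$ for the total weight, $w(I)$ for the weight of the edges inside a vertex set $I$, and $w_+$, $w_-$ for the positive and negative parts of $w$. By Farkas' lemma, $G$ has a fractional $K_r$-decomposition if and only if $w(G)\ge0$ for every valid $w$.

The main work is the next lemma. One should think of $K_0(y,z)$ as the extent to which the pair $yz$ is forbidden, and of $\Pi$ as an unwanted excess in the pair probabilities.

\begin{lemm}\label{random}
Let $V$ be a finite set, let $g,\rho_0:V\to(0,\infty)$, and let $K_0:V^2\to[0,1]$ be symmetric and equal to $1$ on the diagonal. Suppose that
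\[
\sum_zK_0(y,z)\rho_0(z)g(z)\le g(y)\qquad\text{for all }y\in V.
\]
Put $R=\sum_y\rho_0(y)$ and $\beta=\max g/\min g$. Then there are a random set $I\subseteq V$ and a symmetric function $\Pi\ge0$ on $V^2$, vanishing wherever $K_0=1$, such that
\begin{enumerate}
\item[(i)] $\Pp(y,z\in I)=\rho_0(y)\rho_0(z)\bigl(1-K_0(y,z)\bigr)+\Pi(y,z)$ for $y\ne z$;
\item[(ii)] $\sum_{y,z}g(y)g(z)\Pi(y,z)\le0.3\sum_y\rho_0(y)g(y)^2$;
\item[(iii)] $\Pp(|I|\le R-\lambda)\le\exp\bigl(-\lambda^2/(8\beta R)\bigr)$ for $0\le\lambda\le R$.
\end{enumerate}
\end{lemm}

We first set up the process behind this lemma and prove the inequality that controls it. Fix $V$ and $g$. A \emph{state} consists of a function $\rho:V\to[0,\infty)$ and a symmetric function $K:V^2\to[0,1]$ equal to $1$ on the diagonal. For a state, put
\[
\Kb=1-K,\qquad\mu=g\rho,\qquad D(y)=\sum_u\mu(u)K(u,y),\qquad s=g-D,\qquad d=D/g.
\]
The state is \emph{admissible} if $D\le g$. Note that $D(u)\ge\mu(u)$. In sums weighted by $\mu$, we omit vertices with $\mu=0$. Define
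\begin{align*}
\delta(x,y)&=\sum_u\mu(u)K(u,x)K(u,y),\\
t(x,y,z)&=\sum_u\frac{\mu(u)K(u,x)K(u,y)K(u,z)}{\max\bigl(D(u),\min(D(x),D(y),D(z))\bigr)},\\
e(x,y)&=\delta(x,y)-\sum_z\mu(z)\Kb(x,z)\Kb(y,z)\,t(x,y,z).
\end{align*}
All three functions are symmetric. We have $0\le t\le1$: if $D(x)$ is the least of $D(x),D(y),D(z)$, then every denominator is at least $D(x)$, while the numerators sum to at most $D(x)$.

For vertices $u,x,y$, put
\begin{align*}
b&=\sum_z\mu(z)K(u,z)\Kb(x,z)\Kb(y,z),\\
a&=\sum_z\mu(z)K(u,z)K(x,z)\Kb(y,z),\\
a'&=\sum_z\mu(z)K(u,z)\Kb(x,z)K(y,z).
\end{align*}
Exchanging $x$ and $y$ exchanges $a$ and $a'$, and
\begin{equation}\label{abc}
a+b=D(u)-\delta(u,y),\qquad a'\le\delta(u,y),\qquad\delta(x,y)\le D(y)-a'.
\end{equation}
Each denominator in $t$ lies between $D(u)$ and $\max(D(u),D(y))$, and $b\le D(u)$. Hence
\begin{equation}\label{ebound}
0\le e(x,y)\le\sum_u\mu(u)K(u,x)K(u,y)\,q,\qquad\text{where }q=1-\frac b{\max(D(u),D(y))}.
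\end{equation}

\begin{lemm}\label{key}
In every admissible state,
\begin{multline*}
\sum_{x,y}\mu(x)\mu(y)\Kb(x,y)\left[\bigl(1-0.6\,d(y)\bigr)e(x,y)+0.3\,\frac{e(x,y)^2}{g(y)}\right]\\
\le\sum_{u,y}\mu(u)\mu(y)K(u,y)\bigl[0.3\,D(u)+0.6\,d(y)s(u)\bigr].
\end{multline*}
\end{lemm}

\begin{proof}
By (\ref{abc}), (\ref{ebound}) and the Cauchy--Schwarz inequality,
\[
\frac{e(x,y)^2}{g(y)}\le d(y)\sum_u\mu(u)K(u,x)K(u,y)\,q^2\left(1-\frac{a'}{D(y)}\right).
\]
Let $\varphi(\zeta)=0.65\,\zeta+0.2\,(\zeta-\frac12)_+$. The left side of the lemma is at most
\begin{equation}\label{cherries}
\sum_{u,x,y}\mu(u)\mu(x)\mu(y)K(u,x)K(u,y)\Kb(x,y)\,\Gamma,
\end{equation}
where
\[
\Gamma=\bigl(1-0.6\,d(y)\bigr)q+0.3\,d(y)\,q^2\left(1-\frac{a'}{D(y)}\right)+\varphi\left(\frac{a'}{D(u)}\right)-\varphi\left(\frac a{D(u)}\right).
\]
Indeed, the two $\varphi$-terms cancel in (\ref{cherries}) when $x$ and $y$ are exchanged.

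For fixed $u$ and $y$ we have $\sum_x\mu(x)K(u,x)\Kb(x,y)=D(u)-\delta(u,y)$. Let $N(u,y)$ be this number multiplied by the maximum of $\Gamma$ over all $a,b,a'\ge0$ with $a+b=D(u)-\delta(u,y)$ and $a'\le\delta(u,y)$. Then (\ref{cherries}) is at most $\sum_{u,y}\mu(u)\mu(y)K(u,y)N(u,y)$. So it suffices to prove that
\begin{equation}\label{edge}
N(u,y)+N(y,u)\le0.3\bigl(D(u)+D(y)\bigr)+0.6\bigl(d(y)s(u)+d(u)s(y)\bigr).
\end{equation}
By symmetry and scaling, assume that $D(u)=1$ and $D(y)=p\le1$. Put $C=\delta(u,y)$ and $\ell=p-C\ge0$. In both $N(u,y)$ and $N(y,u)$ we now have $q=1-b$.

Since $s=D(1-d)/d$,
\[
d(y)s(u)+d(u)s(y)\ge p\left[\frac{d(y)}{d(u)}\bigl(1-d(u)\bigr)+\frac{d(u)}{d(y)}\bigl(1-d(y)\bigr)\right]\ge p\bigl[2-d(u)-d(y)\bigr].
\]
The second inequality holds because the difference of its two sides is $p\,\bigl(d(y)-d(u)\bigr)\bigl(\frac1{d(u)}-\frac1{d(y)}\bigr)\ge0$.

Now regard $d(u)$ and $d(y)$ as free parameters in $[0,1]$. Let $N'$ be the value of $N(y,u)$ at $d(u)=1$. Then $N(y,u)\le N'+0.6\,p\,(1-d(u))$, because $\ell\le p$. Also $N(u,y)$ is convex in $d(y)$; let $N_0$ and $N_1$ be its values at $d(y)=0$ and $d(y)=1$. Thus (\ref{edge}) follows from the two inequalities
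\begin{equation}\label{two}
N_0+N'\le0.3+0.9p\qquad\text{and}\qquad N_1+N'\le0.3+0.3p.
\end{equation}

\emph{Bounding $N'$.} Here $a+b=\ell$ and $a'\le C$, and
\[
\Gamma\le0.4\,q+0.3\,q^2(1-a')+\varphi(a'/p)-0.65\,a.
\]
The right side increases with $a'$, so we may take $a'=C$. The maximum of $(1-\zeta)\varphi(\zeta)$ on $[0,1]$ is less than $0.166$, and therefore $\ell\varphi(C/p)\le0.166\,p$. In particular,
\begin{equation}\label{crude}
N'\le0.7\,\ell+0.166\,p.
\end{equation}
For a finer bound, note that the right side is convex in $b$ once we substitute $a=\ell-b$ and $q=1-b$. At $b=\ell$ and at $b=0$ it exceeds $0.4(1-\ell)+\varphi(C/p)$ by $0.3(1-\ell)^2(1-C)$ and by $0.3(1-C)-0.25\,\ell$, respectively. Multiplying by $\ell$, and using $\ell(1-\ell)^2\le\frac4{27}$, we get
\begin{equation}\label{fine}
N'\le0.4\,\ell(1-\ell)+0.166\,p+B,\qquad B=\max\left(\tfrac2{45}(1-C),\ 0.09(1-C)^2\right).
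\end{equation}

\emph{The first inequality of (\ref{two}).} For $N_0$ we have $q=C+a$ and $\Gamma=C+a-\varphi(a)+\varphi(a')$. This increases with $a$ and with $a'$, so
\[
N_0=(1-C)\bigl(1-\varphi(1-C)+\varphi(C)\bigr)=(1-C)(0.25+1.5C).
\]
By (\ref{crude}) and $p=C+\ell$,
\[
N_0+N'-0.3-0.9p\le-0.05+0.516\,C-1.5\,C^2<0.
\]

\emph{The second inequality of (\ref{two}).} For $N_1$ we have $a+b=1-C$ and, as $p\le1$,
\[
\Gamma\le0.4\,q+0.3\,q^2(1-a')+\varphi(a')-0.65\,a.
\]
Again we may take $a'=C$ and $b\in\{0,1-C\}$. This gives
\[
N_1\le(1-C)\bigl(0.4\,C+\varphi(C)\bigr)+A,\qquad A=(1-C)^2\max\bigl(0.05,\ 0.3\,C^2\bigr).
\]
We have $0.4\,\ell(1-\ell)-0.134\,\ell<0.045$. By (\ref{fine}), it is therefore enough to show that
\[
f=(1-C)\bigl(0.4\,C+\varphi(C)\bigr)+A+B-0.134\,C
\]
is at most $0.255$. Note that $0.3\,C^2(1-C)^2\le0.01875$.

If $C\le\frac12$, then $B=0.09(1-C)^2$. According to the term attaining the maximum in $A$, either
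\[
f=0.14+0.636\,C-0.91\,C^2<0.252\qquad\text{or}\qquad f\le0.10875+0.736\,C-0.96\,C^2<0.25.
\]
If $C\ge\frac12$, then $A\le0.01875$ and $B\le0.045(1-C)$, so
\[
f\le-0.03625+1.171\,C-1.25\,C^2<0.24.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{random}]
We run a continuous-time process, starting from $I=\emptyset$ and the admissible state $(\rho_0,K_0)$. Each vertex $x$ is selected at rate $\mu(x)$. When $x$ is selected, we add it to $I$ and make the simultaneous replacements
\[
\rho(y)\leftarrow\rho(y)\Kb(x,y),\qquad\Kb(y,z)\leftarrow\Kb(y,z)\bigl(1-t(x,y,z)\bigr).
\]
Between selections, $K$ is constant and $\rho(y)$ has derivative $-s(y)\rho(y)$.

Selecting $x$ changes $D(y)$ to
\[
\sum_z\mu(z)\Kb(x,z)\bigl[K(y,z)+\Kb(y,z)t(x,y,z)\bigr]=D(y)-e(x,y).
\]
Since $e\ge0$, none of $\rho$, $\Kb$ and $D$ ever increases, and the state stays admissible. A selected vertex has $\rho=0$ from then on, so there are at most $|V|$ selections.

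Let $\cL$ be the generator of the process. The rates are bounded, and the functions $X$ considered below are bounded and smooth in $\rho$. Thus $\E X_T=X_0+\E\int_0^T\cL X$. First,
\begin{equation}\label{one}
\cL\rho(y)=-\bigl(D(y)+s(y)\bigr)\rho(y)=-\mu(y),\qquad\cL\,\mathbf 1_{y\in I}=\mu(y).
\end{equation}
Hence $\E\rho(y)$ decays exponentially and $\rho\to0$ almost surely. The set in the lemma is the final value of $I$.

For $y\ne z$, consider
\[
X=\mathbf 1_{y\in I}\mathbf 1_{z\in I}+\mathbf 1_{y\in I}\,\rho(z)+\rho(y)\mathbf 1_{z\in I}+\rho(y)\rho(z)\Kb(y,z).
\]
If $y$ or $z$ is already in $I$, then $\cL X=0$ by (\ref{one}). Otherwise the first three terms contribute $(g(y)+g(z))\rho(y)\rho(z)\Kb(y,z)$ to $\cL X$. The last term contributes $\rho(y)\rho(z)\Kb(y,z)$ times
\[
\sum_x\mu(x)\bigl[\Kb(x,y)\Kb(x,z)(1-t(x,y,z))-1\bigr]-s(y)-s(z)=e(y,z)-g(y)-g(z).
\]
So in all cases $\cL X=\rho(y)\rho(z)\Kb(y,z)e(y,z)$. This proves (i) with
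\[
\Pi(y,z)=\E\int_0^\infty\rho(y)\rho(z)\Kb(y,z)e(y,z).
\]
This function is non-negative and vanishes wherever $K_0=1$.

For (ii), let $\Phi=0.3\sum_y\rho(y)D(y)^2$. Between selections, $D(y)$ has derivative $-\sum_u\mu(u)K(u,y)s(u)$. Therefore
\begin{align*}
\cL\Phi={}&-0.3\sum_y\mu(y)D(y)^2-0.6\sum_{u,y}\mu(u)\mu(y)K(u,y)d(y)s(u)\\
&+0.3\sum_{x,y}\mu(x)\mu(y)\Kb(x,y)\left[\frac{e(x,y)^2}{g(y)}-2\,d(y)e(x,y)\right].
\end{align*}
As $\sum_u\mu(u)D(u)^2=\sum_{u,y}\mu(u)\mu(y)K(u,y)D(u)$, Lemma~\ref{key} says exactly that
\[
\sum_{x,y}\mu(x)\mu(y)\Kb(x,y)e(x,y)\le-\cL\Phi.
\]
On integrating, we find that $\sum_{y,z}g(y)g(z)\Pi(y,z)$ is at most the initial value of $\Phi$. Since $D\le g$, this gives (ii).

For (iii), let $k(x)=\sum_y\rho(y)K(x,y)$ be the mass that selecting $x$ would remove. We have $k(x)\le D(x)/\min g\le\beta$. Let $Q\le R$ be the mass removed by all selections so far. For $0\le\theta\le\frac12$, put
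\[
Y=\exp\Bigl(-\theta\Bigl(|I|+\sum_y\rho(y)\Bigr)-\theta^2\bigl(|I|+\beta Q\bigr)\Bigr).
\]
We have $(k(x)-1)^2\le1+\beta k(x)$, and $\exp(\zeta-\zeta^2)\le1+\zeta$ for $\zeta\ge-\frac12$. So selecting $x$ multiplies $Y$ by at most $1+\theta(k(x)-1)$. Between selections, $\log Y$ has derivative
\[
\theta\sum_y\rho(y)s(y)=\theta\sum_x\mu(x)\bigl(1-k(x)\bigr).
\]
Thus $\cL Y\le0$, and the limit of $Y$ has expectation at most $\exp(-\theta R)$. By Markov's inequality,
\[
\Pp(|I|\le R-\lambda)\le\exp(-\theta\lambda+2\theta^2\beta R).
\]
Taking $\theta=\lambda/(4\beta R)$ gives (iii).
\end{proof}

We return to graphs. Fix $0<\epsilon<\frac1{10}$, let $r$ be large in terms of $\epsilon$, and put
\[
m=\lceil r^{3/2}\rceil,\qquad R=(1+\epsilon)r.
\]
We first treat graphs on $m$ vertices, with some room to spare.

\begin{lemm}\label{small}
Let $G$ be a graph on $m$ vertices in which each vertex has at most $(0.7-4\epsilon)m/r$ non-neighbours. Then every valid weighting $w$ satisfies $w(G)\ge\frac\epsilon R\,w_+(G)$.
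\end{lemm}

\begin{proof}
Every clique with fewer than $r$ vertices extends greedily to an $r$-clique. So if $w_+=0$, then validity forces $w=0$. Assume therefore that $w_+\ne0$, and extend $w$ by zero to non-adjacent pairs.

Let $V=V(G)$ and $\rho_0=R/m$. For functions $f,f'$ on $V$ and $M$ on $V^2$, write
\[
\langle f,f'\rangle=\rho_0\sum_yf(y)f'(y),\qquad(Mf)(y)=\rho_0\sum_zM(y,z)f(z),\qquad[M]=\rho_0^2\sum_{y,z}M(y,z),
\]
and $\|f\|^2=\langle f,f\rangle$. Let $H$ be the indicator function of the non-adjacent pairs, including the diagonal. It is symmetric and $H\mathbf 1\le(1+\epsilon)(0.7-4\epsilon)$, so
\begin{equation}\label{norm}
\langle f,Hf\rangle\le(0.7-3\epsilon)\|f\|^2.
\end{equation}
Put $W=[w_+]>0$ and $\sigma=\epsilon\sqrt W/R$. For $g:V\to[0,\infty)$, let
\[
T(g)=\rho_0^2\sum_{y,z}\bigl(w(y,z)-g(y)g(z)\bigr)_+,
\]
and choose $g$ to minimise
\[
\Psi(g)=\|g\|^2-\langle g,Hg\rangle+T(g)-\left(\sigma+\frac{\epsilon\|g\|}{\sqrt R}\right)\langle g,\mathbf 1\rangle.
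\]
A minimiser exists by (\ref{norm}) and the inequality $\langle g,\mathbf 1\rangle\le\sqr R\,\|g\|$. It is positive everywhere, because raising a zero coordinate to $\tau$ changes $\Psi$ by at most $\rho_0(\tau^2-\sigma\tau)$.

Replace the positive part on each edge by a variable constrained to be at least $0$ and at least $w(y,z)-g(y)g(z)$. Raising these variables makes all the constraints strict, so the Karush--Kuhn--Tucker conditions apply. They give a symmetric function $\kappa:V^2\to[0,1]$, supported on the edges, with
\[
\kappa(y,z)=1\ \text{ if }w(y,z)>g(y)g(z),\qquad\kappa(y,z)=0\ \text{ if }w(y,z)<g(y)g(z),
\]
such that $K_0=H+\kappa$ satisfies
\begin{equation}\label{kkt}
2(g-K_0g)=\sigma+\frac{\epsilon\|g\|}{\sqrt R}+\frac{\epsilon\langle g,\mathbf 1\rangle}{\sqrt R\,\|g\|}\,g.
\end{equation}
In particular $K_0g\le g$ and $\min g\ge\epsilon\|g\|/(2\sqrt R)$. Also $\max g\le\|g\|/\sqrt{\rho_0}$. Hence Lemma~\ref{random} applies, with $\beta\le2\sqrt m/\epsilon$. The resulting set $I$ is almost surely a clique of $G$, by (i).

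Let $S=\|g\|^2+T(g)$. Then $W\le\langle g,\mathbf 1\rangle^2+T(g)\le RS$, so $\sigma\langle g,\mathbf 1\rangle\le\epsilon S$. Taking the inner product of (\ref{kkt}) with $g$ yields
\[
\langle g,K_0g\rangle\ge(1-\epsilon)\|g\|^2-\tfrac12\epsilon S.
\]
Write $w\kappa$ for the pointwise product. Together with (\ref{norm}), the last inequality gives
\[
[w\kappa]=\langle g,\kappa g\rangle+T(g)\ge(0.3+2\epsilon)\|g\|^2-\tfrac12\epsilon S+T(g)\ge0.3\|g\|^2+\tfrac32\epsilon S.
\]
If $\Pi(y,z)>0$, then $K_0(y,z)<1$, and so $w(y,z)\le g(y)g(z)$. By (i) and (ii),
\begin{equation}\label{upper}
2\,\E w(I)=[w]-[w\kappa]+\sum_{y,z}w(y,z)\Pi(y,z)\le[w]-\frac{3\epsilon W}{2R}.
\end{equation}

If $|I|\ge r$, then $w(I)\ge0$, as one sees by summing over the $r$-cliques inside $I$. If $|I|<r$, then extending $I$ to an $r$-clique shows that $w(I)\ge-w_+(G)=-W/(2\rho_0^2)$. By (iii) with $\lambda=\epsilon r$,
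\[
\Pp(|I|<r)\le\exp\left(-\frac{\epsilon^3r}{32\sqrt m}\right),
\]
which tends to zero faster than any power of $r$. Since $\rho_0^{-2}=O(r)$, we obtain $2\,\E w(I)\ge-\epsilon W/(2R)$ for large $r$. With (\ref{upper}) this gives $[w]\ge\epsilon W/R$, as required.
\end{proof}

We can now prove Theorem~\ref{main}, with $5\epsilon$ in place of $\epsilon$. Let $G$ be an $n$-vertex graph in which each vertex has at most $(0.7-5\epsilon)n/r$ non-neighbours, and let $w$ be valid. Choose $v_1,\dots,v_m$ independently and uniformly from $V(G)$. Let $G^*$ be the graph on $\{1,\dots,m\}$ in which $ij$ is an edge when $v_iv_j\in E(G)$, and give this edge the weight $w^*(ij)=w(v_iv_j)$. Every $r$-clique of $G^*$ corresponds to an $r$-clique of $G$, so $w^*$ is valid.

Let $\mathcal G$ be the event that $G^*$ satisfies the hypothesis of Lemma~\ref{small}. Condition on the values of any two of the samples. By Chernoff's inequality and a union bound over the $m$ vertices, $\mathcal G$ then fails with probability at most $m\exp(-\Omega(\epsilon^2\sqrt r))$. This is at most $\eta=\epsilon/R$ for large $r$.

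On $\mathcal G$, Lemma~\ref{small} gives $w^*_-(G^*)\le(1-\eta)\,w^*_+(G^*)$. Taking expectations,
\[
(1-\eta)\frac{m(m-1)}{n^2}\,w_-(G)\le\E\bigl[\mathbf 1_{\mathcal G}\,w^*_-(G^*)\bigr]\le(1-\eta)\frac{m(m-1)}{n^2}\,w_+(G).
\]
Hence $w(G)\ge0$. By Farkas' lemma, $G$ has a fractional $K_r$-decomposition, and Theorem~\ref{main} is proved.

\section{Conclusion}

Let $\delta_r$ be the asymptotic minimum degree threshold for $K_r$-decompositions of $K_r$-divisible graphs. Theorems~\ref{lower} and~\ref{exact} show that
\[
\frac7{10}\le\liminf_{r\to\infty}r(1-\delta_r)\le\limsup_{r\to\infty}r(1-\delta_r)\le2\sqrt2-2,
\]
and the same bounds hold for the fractional threshold. The exact constant remains open, and our argument gives nothing for small cliques such as $K_4$. The constant $\frac7{10}$ comes only from the factor $0.3$ in Lemma~\ref{random}(ii). If that lemma holds with $3-2\sqrt2\approx0.172$ in place of $0.3$, then the rest of the proof shows that the construction of~\cite{dhlp} is asymptotically optimal.

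\end{document}
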